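# Maximal Hilbert transforms and maximal averages along dilated curves: the critical exponent for every set of dilations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $H_u$ be the Hilbert transform along the dilate $u\gamma$ of a monomial curve in $\mathbb R^d$, and let $U\subset(0,\infty)$. For all $1<p<\infty$ we determine the $L^p$ norm of $\sup_{u\in U}|H_uf|$, up to an arbitrarily small loss in one exponent. For $p>d$ the norm is comparable to $\sqrt{\log(e+\mathfrak N(U))}$, where $\mathfrak N(U)$ counts the dyadic intervals that meet $U$. If $\mathfrak N(U)<\infty$ and $U$ has upper Minkowski dimension $\beta$, the critical exponent is $\max(1+\beta,d\beta)$. The same exponent is critical for the helical maximal function with dilations restricted to $U$.

## 1. Introduction

Let $d\ge2$, $0<\alpha_1<\dots<\alpha_d$, and $c_i^\pm\in\mathbb R\setminus\{0\}$. A *monomial curve* is
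$$\gamma(s)=(c_1^\pm|s|^{\alpha_1},\dots,c_d^\pm|s|^{\alpha_d}),\qquad \pm s>0 .$$
We assume that its two branches are different sets; otherwise $H_u$ below is a multiple of the identity. For nonempty $U\subset(0,\infty)$ put
$$H_uf(x)=\mathrm{p.v.}\!\int f(x+u\gamma(s))\frac{ds}s,\qquad \mathcal H^Uf=\sup_{u\in U}|H_uf|,$$
$$\mathcal M^Uf(x)=\sup_{u\in U}\sup_{r>0}\frac1r\int_{-r}^r|f(x+u\gamma(s))|\,ds .$$

Let $U_n=2^{-n}U\cap[1,2)$ and $\mathfrak N(U)=\#\{n:U_n\neq\emptyset\}$. Let $N(U,\delta)$ be the supremum over $n$ of the least number of intervals of length $\delta$ that cover $U_n$. Define
$$\sigma(p)=\min\Big(\frac1d,1-\frac1p\Big),\qquad \mathcal K_p(U)=\sup_{0<\delta\le1}\delta^{\sigma(p)}N(U,\delta)^{1/p},\qquad \beta(U)=\limsup_{\delta\to0}\frac{\log N(U,\delta)}{\log(1/\delta)} .$$
Always $\mathcal K_p\ge1$, and $\mathcal K_p\le2$ for $p\ge d$. Moreover, $\mathcal K_p(U)$ is finite for $p>p_U$ and infinite for $p<p_U$, where
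$$p_U=\max\big(1+\beta(U),\ d\,\beta(U)\big).$$

A smooth curve $\gamma:[0,1]\to\mathbb R^d$ is *nondegenerate* if the matrix $\Gamma(s)=[\gamma'(s)\ \cdots\ \gamma^{(d)}(s)]$ is invertible for all $s$. For $\chi\in C_c^\infty(0,1)$ write
$$A_tf(x)=A^{\gamma,\chi}_tf(x)=\int f(x+t\gamma(s))\chi(s)\,ds .$$
Compact arcs of a monomial curve that avoid the origin are nondegenerate, by a Vandermonde determinant.

### Previous results

* For $d=2$, Guo, Roos, Seeger and Yung treated $p>2$ in [13] and $p\le 2$ in [14]. The critical exponent is $1+\beta$, as in the theorem of Seeger, Wainger and Wright [21] for circles.
* For $d\geq 3$, Wan [22] proved $\|\mathcal H^U\|_{p\to p}\sim\sqrt{\log(e+\mathfrak N(U))}$ for $p>3$ when $d=3$, and for $p>2d-2$ when $d\ge4$. That paper also proves the lower bound for all $p>1$, and the upper bound for lacunary $U$ when $p>2d^2/(d^2+1)$. It asks what happens for general $U$ below its range.
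* The argument of [22] needs local smoothing of order greater than $1/p$. By Gan–Maldague–Oh [9] and Beltran–Hickman [2], this holds exactly for $p>\max(d,2d-4)$. This is the limit of that method.
* Gan, Oh and Shin [10] recently proved that $\sup_{t>0}|A_tf|$ is bounded on $L^p$ in the sharp range $p>d$. The cases $d=2,3,4$ are in [3], [1, 17] and [9], respectively. Their theorem does not cover $\mathcal H^U$, or restricted sets of dilations with $p\le d$.

### New results

**Theorem 1.** *Let $\gamma$ be a monomial curve in $\mathbb R^d$ and let $1<q<p<\infty$. With constants independent of $U$,*
$$\sqrt{\log(e+\mathfrak N(U))}+\mathcal K_p(U)\ \lesssim\ \|\mathcal H^U\|_{p\to p}\ \lesssim\ \sqrt{\log(e+\mathfrak N(U))}+\mathcal K_q(U),$$
$$\mathcal K_p(U)\lesssim\|\mathcal M^U\|_{p\to p}\lesssim\mathcal K_q(U).$$
*In particular:*

1. *For $p>d$ and every $U$, we have $\|\mathcal H^U\|_{p\to p}\sim\sqrt{\log(e+\mathfrak N(U))}$. The range $p>d$ is optimal up to the endpoint.*
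2. *For lacunary $U$ the same holds for all $1<p<\infty$, with constants depending on the lacunarity ratio.*
3. *For $p>p_U$, the operator $\mathcal H^U$ is bounded on $L^p$ if and only if $\mathfrak N(U)<\infty$. For $1<p<p_U$ it is unbounded.*

**Theorem 2.** *Let $\gamma$ be any nondegenerate curve, $0\le\chi\not\equiv0$, and $1<q<p<\infty$. With constants independent of $U$,*
$$\mathcal K_p(U)\lesssim\Big\|f\mapsto\sup_{u\in U}|A_uf|\Big\|_{p\to p}\lesssim\mathcal K_q(U).$$
*Thus this operator is bounded for $p>p_U$ and unbounded for $1<p<p_U$.*

For $d\ge3$, Theorem 1 answers Wan's question except at $p=p_U$, which we do not decide. Theorem 2 contains the theorem of [10] as the case $U=(0,\infty)$, and our proof does not use [10]. For a comparison below $p=d$, take $d=3$ and $\beta=1/2$. The sharp fixed-time Sobolev estimates give boundedness for $p>5/3$, whereas the true threshold is $3/2$.

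### Method and credit

The main new estimate is Theorem 3, a fixed-time inequality with a positive average of $|f|$ in the denominator. This average is taken over perturbations of the same curve, so maximal estimates improve themselves (Section 3).

The proof of Theorem 3 is a weighted form of the refined decoupling iteration of Guth–Iosevich–Ou–Wang [15]. Refined decoupling is also used in [10], and related multiscale frequency decompositions appear in [8, 9]. Flattening a cone by freezing one coordinate goes back to Pramanik–Seeger [20].

A second new step is the summation over scales in the Hilbert transform without space-time $L^p$ estimates. For this we use an inequality of Burkholder–Rosenthal type (Lemma 6).

### Results used

We use standard Littlewood–Paley theory, the Fefferman–Stein inequality, interpolation, and the following four results.

**(D) Decoupling** ([4]; see [12] for the formulation with boxes). Let $g(u)=(u,u^2/2!,\dots,u^\kappa/\kappa!)$. For $a=1,\dots,K$ let
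$$\theta_a=\Big\{g(u)+\sum_{e=1}^\kappa\lambda_eg^{(e)}(u):\ \tfrac{a-1}K\le u\le\tfrac aK,\ |\lambda_e|\le CK^{-e}\Big\}.$$
If $F_a$ has Fourier support in $\theta_a$ and $2\le p\le\kappa(\kappa+1)$, then for every $\eta>0$,
$$\Big\|\sum_a F_a\Big\|_p\lesssim_{\eta,C}K^\eta\Big(\sum_a\|F_a\|_p^2\Big)^{1/2}.$$

**(LS) Decay for large $p$** ([18, Theorem 1.3], or [19] for $d=2$, together with Sobolev embedding in $t$). Let $\gamma$ be nondegenerate. For every sufficiently large $p<\infty$ there is $c>0$ such that
$$\Big\|\sup_{1\le t\le2}|A_tf|\Big\|_p\lesssim R^{-c}\|f\|_p$$
whenever $\hat f$ is supported in $|\xi|\sim R\ge 1$.

**(CWW) Chang–Wilson–Wolff inequality** ([7, 11]; in this form, [22, Proposition 3.3 and Lemma 3.5]). On $\mathbb R$, let $\mathfrak D$ be the dyadic martingale square function, $M$ the Hardy–Littlewood operator, $M_sF=(M|F|^s)^{1/s}$, and $\Pi_k$ the Littlewood–Paley projections. For $0<\epsilon<1/2$ and $s>1$,
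$$|\{|F|>4\lambda,\ \mathfrak DF\le\epsilon\lambda\}|\le Ce^{-c/\epsilon^2}|\{MF>\lambda\}|,\qquad \mathfrak DF\lesssim_s\Big(\sum_k(M_sM\Pi_kF)^2\Big)^{1/2}.$$

**(Ka) Karagulyan's construction** ([16]; [13, Proposition 8.5]). Let $J=2^m-1$, and let $S_1,\dots,S_J\subset\mathbb R^2$ be disjoint sets, each containing arbitrarily large balls. Then there is a nonzero $f=\sum f_a\in L^2$ with $\operatorname{supp}\hat f_a\subset S_a$ and
$$\Big\|\max_b\Big|\sum_{a\ge b}f_a\Big|\Big\|_2\ge\frac{\sqrt m}{100}\|f\|_2.$$

## 2. A weighted fixed-time estimate

Call a family of pairs $(\gamma,\chi)$ *admissible* if it is bounded in $C^\infty[0,1]$, the determinants $|\det\Gamma|$ are uniformly bounded below, and all $\chi$ are supported in one compact subinterval of $(0,1)$. Constants may depend on the family. For $y\in\mathbb R^d$ put
$$\gamma_y(s)=\gamma(s)+\Gamma(s)y .$$

**Theorem 3.** *Fix an admissible family and $\varepsilon>0$. For each $R\ge1$ there is a function $\omega>0$ on $\mathbb R^d$ satisfying*
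$$\int\omega\lesssim R^\varepsilon,\qquad\int_{|y|>c}(1+|y|)\,\omega(y)\,dy\lesssim_cR^{-1}\quad\text{for every }c>0,\tag{2.1}$$
*with the following property. Let $(\gamma,\chi)$ belong to the family. Let $f\in L^2$, $|f|\le1$ and $\operatorname{supp}\hat f\subset\{R/4\le|\xi|\le4R\}$. Put*
$$W=\int\omega(y)\,A_1^{\gamma_y,|\chi|}|f|\,dy.$$
*Then $|A_1f|\lesssim W$, and*
$$\int\frac{|A_1f|^{2d-2}}{W^{d-2}}\,dx\lesssim R^{-1+\varepsilon}\|f\|_2^2 .\tag{2.2}$$

*Proof.* Let $\eta>0$ be small in terms of $\varepsilon$ and $d$, and let $K=\lceil R^\eta\rceil+1$. Implicit constants may depend on $\eta$. The exponent in a factor $K^{O(1)}$ depends only on $d$.

**Step 1: decomposition.** Let $Z(s,\xi)=\Gamma(s)^T\xi$, so that $Z_j=\langle\gamma^{(j)}(s),\xi\rangle$. For $\xi\in\operatorname{supp}\hat f$, this vector lies in a fixed annulus $\mathcal Z=\{|z|\sim R\}$. For $z\in\mathbb R^d$ and $1\le j\le d$ define
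$$\rho_z(r)=\max(1,|z_1|r,\dots,|z_d|r^d),\qquad b_j(z)=\inf_{0<r\le1}r^{-j}\rho_z(r).$$
Since $\rho_z(r)\ge\max(1,r^d\rho_z(1))$ for $r\le 1$, we have on $\mathcal Z$
$$|z_j|\le b_j,\qquad R^{1/d}\lesssim b_1\le\dots\le b_d=\rho_z(1)\sim R.\tag{2.3}$$
If $|z_j'-z_j|\le b_j(z)/2$ for all $j$, then $|\rho_{z'}-\rho_z|\le\rho_z/2$ on $(0,1]$. Hence
$$\tfrac12b_j(z)\le b_j(z')\le\tfrac32b_j(z).\tag{2.4}$$

Let $Q(z,a)=\{z':|z_j'-z_j|\le aK^{-d}b_j(z)\text{ for all }j\}$. Choose a maximal set of points $z^\nu\in\mathcal Z$ for which the boxes $Q(z^\nu,1/10)$ are disjoint. By (2.4), the boxes $Q(z^\nu,1/2)$ cover $\mathcal Z$. Also by (2.4), intersecting boxes $Q(z^\nu,1)$ have comparable sides, and so these boxes have bounded overlap.

By (2.3) and comparison of volumes, there are $O(K^{d^2})$ points $z^\nu$ for each choice of the dyadic sizes of $b_1,\dots,b_d$. There are $O(\log^d(2R))$ such choices. So there are $\lesssim K^{O(1)}$ points in all.

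Take bumps $\varphi_\nu$ adapted to $Q(z^\nu,1)$ and equal to $1$ on $Q(z^\nu,1/2)$. Put $\Phi_\nu=\varphi_\nu\prod_{\nu'<\nu}(1-\varphi_{\nu'})$. Then $\sum\Phi_\nu=1$ on $\mathcal Z$, and $\Phi_\nu$ is a bump adapted to $Q(z^\nu,1)$. With $w_j=K^{-d}b_j(z^\nu)$ we can therefore write
$$\Phi_\nu(z)=\int e^{iz\cdot y}\phi_\nu(y)\,dy,\qquad|\phi_\nu(y)|\lesssim\omega_\nu(y):=\frac{w_1\cdots w_d}{(1+|(w_1y_1,\dots,w_dy_d)|)^{6d}} .$$
Put $\omega=\sum\omega_\nu$. For small $\eta$ we have $w_j\gtrsim R^{1/(2d)}$. Thus $\int\omega_\nu\lesssim1$ and $\int_{|y|>c}(1+|y|)\omega_\nu\lesssim_c R^{-2}$, which gives (2.1).

Fix $\nu$, and write $z,\rho,b_j,\Phi$ for the corresponding objects. For an interval $J\subset[0,1]$ let
$$G_J(x)=\int_J\!\int\phi_\nu(y)f(x+\gamma_y(s))\,dy\,\chi(s)\,ds,\qquad W_J(x)=\int_J\!\int\omega_\nu(y)|f(x+\gamma_y(s))|\,dy\,|\chi(s)|\,ds.$$
Then
$$|G_J|\lesssim W_J\lesssim|J|,\qquad\widehat{G_J}(\xi)=\hat f(\xi)\int_Je^{i\xi\cdot\gamma(s)}\Phi(Z(s,\xi))\chi(s)\,ds.\tag{2.5}$$
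Each $W_J$ is either everywhere positive or identically zero. We omit intervals of the second kind from all sums.

Summing $G=G_{[0,1]}$ over $\nu$ gives $A_1f$, and summing $W_{[0,1]}$ gives $W$. So $|A_1f|\lesssim W$, and it suffices to prove
$$\int|G|^{2d-2}W_{[0,1]}^{2-d}\lesssim K^{O(1)}R^{-1}\|f\|_2^2.\tag{2.6}$$
By (2.5), the left side is $\lesssim\|G\|_2^2$. In particular we may assume that $R$ is large.

**Step 2: the nonstationary case.** Set $z_0=1$, and let $k(r)$ be the largest $j\in\{0,\dots,d\}$ with $|z_j|r^j=\rho(r)$. This is a nondecreasing function of $r$. Let $\ell$ be the least $r\in(0,1]$ with $k(r)\ge2$, or let $\ell=1$ if there is none. Then $\ell\gtrsim R^{-1/2}$, and $\rho(r)=\max(1,|z_1|r)$ for $r\le\ell$.

Suppose that $\rho(\ell)\ge K^{d+1}$. Then $b_1=|z_1|\ge K^{d+1}/\ell$. Each infimum defining $b_j$ is attained in $[\ell,1]$, so $b_{j+1}\le b_j/\ell$. On the support of $\Phi(Z(s,\xi))$ we therefore have
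$$|Z_1|\ge b_1/2,\qquad|\partial_s^iZ_j|\lesssim b_{\min(i+j,d)}\le b_j\ell^{-i}.$$
Hence $|\partial_s^i(\Phi(Z)\chi)|\lesssim(K^d/\ell)^i$ and $|\partial_s^i(1/Z_1)|\lesssim b_1^{-1}\ell^{-i}$. The derivative of the phase in (2.5) is $Z_1$, so each integration by parts gains $K^d/(\ell b_1)\le K^{-1}$. After $\lceil1/\eta\rceil$ integrations we get $\|G\|_2\lesssim R^{-1}\|f\|_2$, which proves (2.6).

**Step 3: the scales.** Now suppose that $\rho(\ell)<K^{d+1}$. Then $\ell<1$. Let $r_m=K^{-m}$, and let $n$ be the largest integer with $r_n\ge\ell$. Write $k_m=k(r_m)$. Then
$$n\le1/\eta,\qquad\rho(r_n)\le K^{2d+1},\qquad d\ge k_0\ge\dots\ge k_n\ge2 .$$
Let $\mathcal J_m$ be the partition of $[0,1]$ into intervals of length $r_m$, and put
$$\mathcal E(m,k)=\sum_{J\in\mathcal J_m}\int|G_J|^{2k-2}W_J^{2-k}.$$
Since $|G_J|^2/W_J\lesssim|J|$,
$$\mathcal E(m,k)\lesssim r_m^{k-k'}\mathcal E(m,k')\qquad(2\le k'\le k\le d).\tag{2.7}$$
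If $I$ runs over the $K$ children of $J$, then $W_J=\sum W_I$. For any $a_I\ge0$, Hölder's inequality gives
$$\Big(\sum_Ia_I^2\Big)^{k-1}W_J^{2-k}\le\sum_Ia_I^{2k-2}W_I^{2-k}.\tag{2.8}$$
Together with Cauchy–Schwarz, this yields
$$\mathcal E(m,k)\le K^{k-1}\mathcal E(m+1,k).\tag{2.9}$$

Call $m\in\{0,\dots,n-1\}$ *good* if $m\ge d$ and $k_{m-d}=k_{m+1}$. The sequence $k_m$ drops at most $d-2$ times. So at most $d+(d+1)(d-2)\le d^2$ indices are not good. We claim that
$$\mathcal E(m,k_m)\lesssim K^\eta\,\mathcal E(m+1,k_m)\qquad\text{for good }m.\tag{2.10}$$

**Step 4: proof of (2.10).** Write $k=k_m$ and $r=r_m\le K^{-d}$. We have $\rho(r')=|z_k|r'^k$ for $r/K\le r'\le K^dr$. Testing the definition of $b_j$ at the two ends of this range gives
$$b_k=|z_k|,\qquad \frac{b_jr^j}{\rho(r)}\le K^{j-k}\ \ (j<k),\qquad\frac{b_jr^j}{\rho(r)}\le K^{-d}\ \ (j>k).\tag{2.11}$$
Fix $J=[s_0-r,s_0]\in\mathcal J_m$. Let $V$ be the $d\times(k-1)$ matrix with columns
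$$v_i=\frac{r^{k-i}\gamma^{(k-i)}(s_0)}{z_kr^k},\qquad1\le i\le k-1.$$
For $s\in J$ and $u=(s_0-s)/r\in[0,1]$, Taylor expansion at $s$ gives
$$v_i=\sum_{j=k-i}^d\frac{u^{j-k+i}}{(j-k+i)!}\,\frac{r^j\gamma^{(j)}(s)}{z_kr^k}+O\Big(\frac{r^{d+1}}{\rho(r)}\Big).\tag{2.12}$$

*Frequency supports.* Suppose that $s\in J$ and $Z(s,\xi)\in Q(z,1)$. Put $\zeta_j=r^jZ_j(s,\xi)/(z_kr^k)$. By (2.11),
$$\zeta_k=1+O(K^{-d}),\qquad|\zeta_{k-e}|\le2K^{-e}\ \ (1\le e\le k-1),\qquad|\zeta_j|\le2K^{-d}\ \ (j>k).$$
Also $Rr^{d+1}/\rho(r)\lesssim r\le K^{-d}$. With $g$ as in (D) for $\kappa=k-1$, formula (2.12) becomes
$$V^T\xi=g(u)+\sum_{e=1}^{k-1}\zeta_{k-e}\,g^{(e)}(u)+O(K^{-d}).\tag{2.13}$$
Let $\psi$ be a Schwartz function on $\mathbb R^{k-1}$ with compact Fourier support and $|\psi|\ge1$ on the unit ball. Fix $x$. By (2.13), as $I$ runs over the children of $J$, the functions
$$\tau\mapsto G_I(x+V\tau)\,\psi(K^{-d}\tau)$$
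have Fourier supports in distinct sets $\theta_a$. Let $a_I(x)$ be the norm of this function in $L^{2k-2}(K^{-d(k-1)}d\tau)$, and define $a_J(x)$ in the same way. Since $2\le2k-2\le k(k-1)$, (D) and (2.8) give
$$a_J(x)^{2k-2}W_J(x)^{2-k}\lesssim K^\eta\sum_Ia_I(x)^{2k-2}W_I(x)^{2-k}.\tag{2.14}$$

*The weights vary slowly.* By (2.12), for $s\in J$ the $j$th coordinate of $\Gamma(s)^{-1}V\tau$ is
$$O\big(|\tau|r^j/\rho(r)\big)=O(|\tau|/b_j)=O\big(K^{-d}|\tau|/w_j\big).$$
Replacing $x$ by $x+V\tau$ in $W_I$ amounts to replacing $\omega_\nu(y)$ by $\omega_\nu(y-\Gamma(s)^{-1}V\tau)$. Therefore
$$(1+K^{-d}|\tau|)^{-6d}\lesssim\frac{W_I(x+V\tau)}{W_I(x)}\lesssim(1+K^{-d}|\tau|)^{6d},$$
and the same holds for $W_J$. By Fubini and the rapid decay of $\psi$,
$$\int a_I^{2k-2}W_I^{2-k}\,dx\sim\int|G_I|^{2k-2}W_I^{2-k}\,dx,$$
and likewise for $J$. Integrating (2.14) and summing over $J$ proves (2.10).

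**Step 5: conclusion.** Fix $\xi$. Call an interval *active* if it contains some $s$ with $Z(s,\xi)\in Q(z,1)$. The first coordinate of (2.13) reads $\langle v_1,\xi\rangle=u+O(1/K)$. So at a good index, each interval has $O(1)$ active children. At any other index it has at most $K$. Hence $\mathcal J_n$ contains $\lesssim K^{d^2}$ active intervals. By (2.5) and Plancherel,
$$\mathcal E(n,2)\lesssim K^{d^2}r_n^2\|f\|_2^2 .$$
Combine this with (2.7), (2.9) and (2.10), and use $K^{\eta n}\le K$. We obtain
$$\mathcal E(0,d)\lesssim K^{O(1)}\,r_n^{k_n}\prod_{m=0}^{n-1}r_{m+1}^{k_m-k_{m+1}}\,\|f\|_2^2=K^{O(1)}\prod_{m=0}^{n-1}K^{-k_m}\,\|f\|_2^2 .$$
Finally, $\rho(r_{m+1})\ge K^{-k_m}\rho(r_m)$. So the last product is at most $\rho(r_n)/\rho(1)\lesssim K^{2d+1}R^{-1}$. This proves (2.6). ∎

## 3. The maximal estimate at one scale

Let $P_R$ have multiplier $\varphi(\xi/R)$. Here $\varphi$ is smooth, real and even, is supported in $\{1/4\le|\xi|\le4\}$, and equals $1$ on $\{1/2\le|\xi|\le2\}$. Fix an even function $\Omega\sim(1+|x|)^{-d-1}$ with Fourier support in the unit ball, and put $\Omega_R=R^d\Omega(R\,\cdot)$. Then
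$$|P_Rf|+R^{-1}|\nabla P_Rf|\lesssim\Omega_R*|f|.$$

**Proposition 4.** *Let $1<p\le d$ and $\kappa>0$. For every admissible family, every nonempty $E\subset[1,2)$ and every $R\ge1$,*
$$\Big\|\sup_{t\in E}|A_tP_Rf|\Big\|_p\lesssim R^\kappa\,\mathcal K_p(E)\|f\|_p,\tag{3.1}$$
*with a constant independent of $E$ and $R$.*

*Proof.* By the fundamental theorem of calculus, (3.1) holds with $\kappa=1$. Let $\theta=d/(2d-2)\in(0,1]$. Assume that (3.1) holds with some $\kappa>0$ for *all* admissible families. We show that it then holds for all admissible families with any exponent greater than $(1-\theta)\kappa$. Iterating this proves the proposition.

*A bilinear estimate.* Fix a family and $\varepsilon>0$. Enlarge the family to contain $(\pm t\gamma,\chi)$ and $(\pm t\gamma,\langle\gamma,e_i\rangle\chi)$ for $1\le t\le2$ and $1\le i\le d$. Let $\omega$ be given by Theorem 3 for the enlarged family. Choose $\tilde\chi\in C_c^\infty(0,1)$ dominating the absolute values of all the cutoffs, and put
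$$L_tf=\int\omega(y)\,A_t^{\gamma_y,\tilde\chi}(\Omega_R*f)\,dy .$$
Let $T_t$ be either $A_tP_R$ or
$$R^{-1}\partial_tA_tP_R=\sum_iA_t^{\gamma,\langle\gamma,e_i\rangle\chi}R^{-1}\partial_iP_R.$$
We claim that for $|f|\le1_X$, $|g|\le1_Y$ and $1\le p\le d$,
$$|\langle T_tf,g\rangle|\lesssim R^\varepsilon\big(R^{-\sigma(p)}|X|^{1/p}|Y|^{1/p'}\big)^\theta\,\langle L_t1_X,1_Y\rangle^{1-\theta}.\tag{3.2}$$

For $p=d$, Hölder's inequality gives
$$\Big(\int_Y|T_tf|\Big)^{2d-2}\le\Big(\int\frac{|T_tf|^{2d-2}}{(L_t1_X)^{d-2}}\Big)\langle L_t1_X,1_Y\rangle^{d-2}\,|Y|^{d-1}.$$
The first factor is $\lesssim R^{-1+\varepsilon}|X|$ by Theorem 3. This proves (3.2) for $p=d$.

The adjoints of $T_t$ and $L_t$ are the corresponding operators for $-\gamma$. So (3.2) also holds for $p=d'$. For $p=1$ it follows from $\|T_tf\|_1\lesssim|X|$ and $|T_tf|\lesssim L_t1_X$. Since $\sigma$ is affine in $1/p$ for $p\in[1,d']$ and for $p\in[d',d]$, geometric means of these three cases give (3.2) in general.

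*Summing over $t$.* Choose $t_1,\dots,t_N\in E$, with $N\le N(E,1/R)$, such that the intervals $I_a=\{t\in[1,2]:|t-t_a|\le1/R\}$ cover $E$. Let $\mathcal Lf=\sup_{t\in\bigcup I_a}L_tf$. We have
$$\sup_{t\in I_a}|A_tP_Rf|\le|A_{t_a}P_Rf|+R\int_{I_a}|R^{-1}\partial_tA_tP_Rf|\,dt.$$
Partition $Y$ into sets $Y_a$, according to which $a$ maximizes the left side. Apply (3.2) to each $Y_a$ and sum by Hölder's inequality. Since $\sum_a|Y_a|^{1/p'}\le N^{1/p}|Y|^{1/p'}$, we get
$$\int_Y\sup_{t\in E}|A_tP_Rf|\lesssim R^\varepsilon\big(\mathcal K_p(E)|X|^{1/p}|Y|^{1/p'}\big)^\theta\Big(\int_Y\mathcal L1_X\Big)^{1-\theta}.\tag{3.3}$$

*Using the hypothesis.* For small $c$, the pairs $(\gamma_y,\tilde\chi)$ with $|y|\le c$ form an admissible family. For these $y$ and for $t\in I_a$,
$$A_t^{\gamma_y,\tilde\chi}(\Omega_R*1_X)\lesssim A_{t_a}^{\gamma_y,\tilde\chi}(\Omega_R*1_X).$$
The function $\Omega_R*1_X$ has frequencies at most $R$. Decompose it dyadically and apply the assumed estimate (3.1) to each piece; the piece with $|\xi|\lesssim1$ is trivial. This shows that the part $|y|\le c$ of $\mathcal L1_X$ has $L^p$ norm $\lesssim R^{\kappa+\varepsilon}\mathcal K_p(E)|X|^{1/p}$.

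The part $|y|>c$ has norm $\lesssim|X|^{1/p}$. This follows from (2.1) and the elementary bound
$$\Big\|\sup_{1\le t\le2}\Omega_R*1_X(\cdot+tv)\Big\|_p\lesssim(1+R|v|)|X|^{1/p}.$$

By (3.3), the maximal operator in (3.1) is therefore of restricted weak type $(p,p)$ with constant
$$\lesssim R^{(1-\theta)\kappa+2\varepsilon}\mathcal K_p(E).$$
It has norm $O(R)$ on $L^1$ and $O(1)$ on $L^\infty$. Marcinkiewicz interpolation gives strong bounds at two exponents close to $p$, one on each side, at an extra cost $R^\varepsilon$. Interpolating between these gives (3.1) with exponent $(1-\theta)\kappa+3\varepsilon$. ∎

**Corollary 5.** *Let $\gamma$ be nondegenerate and $1<q<p<\infty$. There is $c>0$ such that for all nonempty $E\subset[1,2)$ and $R\ge1$,*
$$\Big\|\sup_{t\in E}|A_tP_Rf|\Big\|_p\lesssim R^{-c}\,\mathcal K_q(E)\|f\|_p .$$

*Proof.* Interpolate (LS) with Proposition 4 at the exponent $\min(q,d)$, taking $\kappa$ small. ∎

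## 4. Upper bounds for the positive operators

In Sections 4 and 5 we fix $1<q<p<\infty$ and write $\mathcal K=\mathcal K_q(U)$. By continuity in $u$ and monotone convergence, we may assume that $U$ is finite. Let $M_{\rm str}$ be the composition of the Hardy–Littlewood operators in the $d$ coordinates.

Let $\gamma$ be monomial and let $\Delta_j=\operatorname{diag}(2^{j\alpha_i})$. Take a smooth $\chi_0\ge0$, supported in $(1/2,2)$, with $\sum_j\chi_0(2^{-j}s)=1$ for $s>0$. Put
$$\mu(\xi)=\int e^{i\xi\cdot\gamma(s)}\chi_0(|s|)\frac{ds}s,\qquad\mu^+(\xi)=\int e^{i\xi\cdot\gamma(s)}\chi_0(|s|)\frac{ds}{|s|}.$$
Then $H_u=\sum_j\mu(u\Delta_jD)$ and $\mathcal M^Uf\lesssim\sup_{u\in U,\,j}\mu^+(u\Delta_jD)|f|$.

As observed in [22], the phase is nonstationary when $\xi$ lies in a small conic neighbourhood of the coordinate axes. Hence
$$\mu=a+\sum_{i<i'}\sum_{l\ge1}\mu\,\psi_{ii'}(2^{-l}\cdot).\tag{4.1}$$
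Here $a$ is a Schwartz function with $a(0)=0$. Each $\psi_{ii'}$ is smooth and supported where $1/2\le|\xi|\le2$ and $|\xi_i|\sim|\xi_{i'}|\sim1$. The same decomposition holds for $\mu^+$, without the condition $a(0)=0$.

Fix $i<i'$ and $l$, and write $\mu_l=\mu\,\psi_{ii'}(2^{-l}\cdot)$. For $\lambda=(n,j)\in\mathbb Z^2$ with $U_n\neq\emptyset$, let
$$T_{\lambda,t}=\mu_l(2^nt\Delta_jD),\qquad T^*_\lambda g=\max_{t\in U_n}|T_{\lambda,t}g|.$$
Corollary 5 and rescaling give
$$\|T_\lambda^*g\|_p\lesssim2^{-cl}\mathcal K\|g\|_p.\tag{4.2}$$

For $1\le t\le2$, the multiplier of $T_{\lambda,t}$ is supported where
$$|\xi_i|\sim2^{l-n-j\alpha_i}\quad\text{and}\quad|\xi_{i'}|\sim2^{l-n-j\alpha_{i'}}.$$
Let $f_\lambda$ be a smooth projection of $f$ to this region, so that $T_{\lambda,t}f=T_{\lambda,t}f_\lambda$. Since $\alpha_i\ne\alpha_{i'}$, these regions have bounded overlap. Two-parameter Littlewood–Paley theory gives, uniformly in $l$,
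$$\Big\|\Big(\sum_\lambda|f_\lambda|^2\Big)^{1/2}\Big\|_p\lesssim\|f\|_p.\tag{4.3}$$
All of this applies equally to $\mu^+$.

Restrict $\lambda$ to a finite set, and let $B<\infty$ be the $L^p$ norm of
$$f\mapsto\max_{\lambda}\max_{t\in U_n}\mu^+(2^nt\Delta_jD)|f|.$$
We show that $B\lesssim\mathcal K$. The Schwartz part of $\mu^+$ contributes $O(M_{\rm str}f)$. For $p\ge2$, bound the maximum over $\lambda$ in the other terms by the $\ell^p$ sum. Then (4.2) and (4.3) give $B\lesssim\mathcal K$.

For $p\le2$ we use the Nagel–Stein–Wainger argument in Christ's form, as in [6, 14]. We have
$$|T_{\lambda,t}g|\lesssim\mu^+(2^nt\Delta_jD)M_{\rm str}g.$$
So the map $(g_\lambda)\mapsto(T^*_\lambda g_\lambda)$ has norm $\lesssim B$ on $L^p(\ell^\infty)$. By (4.2) it has norm $\lesssim2^{-cl}\mathcal K$ on $L^p(\ell^p)$. Interpolation and (4.3) give, for both $\mu$ and $\mu^+$,
$$\Big\|\Big(\sum_\lambda(T_\lambda^*f_\lambda)^2\Big)^{1/2}\Big\|_p\lesssim(2^{-cl}\mathcal K)^{p/2}B^{1-p/2}\|f\|_p .$$
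Summing in $l$ yields $B\lesssim1+\mathcal K^{p/2}B^{1-p/2}$, and so $B\lesssim\mathcal K$.

This proves $\|\mathcal M^U\|_{p\to p}\lesssim\mathcal K$. It also proves, with a new $c>0$,
$$\Big\|\Big(\sum_\lambda(T_\lambda^*f_\lambda)^2\Big)^{1/2}\Big\|_p\lesssim2^{-cl}\mathcal K\|f\|_p\qquad(p\le2).\tag{4.4}$$

The upper bound in Theorem 2 follows from the same argument with the index $j$ omitted. Take $\mu^+$ to be the multiplier of $A_1$, and use the ordinary dyadic decomposition in $|\xi|$ in (4.1) and (4.3).

## 5. The upper bound for $\mathcal H^U$

### 5.1. The Schwartz part

We first record a consequence of (CWW), following Grafakos–Honzík–Seeger [11]. Let $\Pi_k$ act in one coordinate $x_i$. For $F_1,\dots,F_N\in L^p(\mathbb R^d)$,
$$\big\|\max_\nu|F_\nu|\big\|_p\lesssim\sqrt{\log(e+N)}\ \Big\|\Big(\sum_k\max_\nu|\Pi_kF_\nu|^2\Big)^{1/2}\Big\|_p.\tag{5.1}$$
To see this, put $F_*=\max|F_\nu|$ and apply (CWW) in the variable $x_i$. Summing in $\nu$ and integrating in $\lambda$ gives
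$$\|F_*\|_p^p\lesssim\epsilon^{-p}\|\max_\nu\mathfrak DF_\nu\|_p^p+Ne^{-c/\epsilon^2}\|MF_*\|_p^p.$$
Take $\epsilon^{-2}$ to be a large multiple of $\log(e+N)$ and absorb the last term. The pointwise bound in (CWW), with $1<s<\min(p,2)$, and the Fefferman–Stein inequality then give (5.1).

Since $a(0)=0$, we can write $a=\sum_i\xi_ia_i$ with $a_i$ Schwartz. Fix $i$, let $b=\xi_ia_i$, and put $S_u=\sum_jb(u\Delta_jD)$. On the region $|\xi_i|\sim1$, the function $b(\xi_1,\dots,\tau\xi_i,\dots,\xi_d)$ has Schwartz seminorms $O(\min(\tau,1/\tau))$. Take $\tau=u2^{j\alpha_i+k}$, rescale, and sum in $j$. This gives
$$|\Pi_kS_uf|\lesssim M_{\rm str}\Pi_kf\qquad\text{uniformly in }u\text{ and }k.$$
The same holds for $S_u'=u\partial_uS_u$, which corresponds to $\xi\cdot\nabla b$. Now
$$\sup_{u\in U}|S_uf|\le\max_{n:U_n\ne\emptyset}|S_{2^n}f|+\int_1^2\max_{n:U_n\ne\emptyset}|S'_{2^nt}f|\,\frac{dt}t .$$
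By (5.1), this has $L^p$ norm $\lesssim\sqrt{\log(e+\mathfrak N(U))}\,\|f\|_p$.

It remains to prove, for some $c'>0$,
$$\Big\|\max_n\max_{t\in U_n}\Big|\sum_jT_{(n,j),t}f\Big|\Big\|_p\lesssim2^{-c'l}\mathcal K\|f\|_p.\tag{5.2}$$
By $L^2$ convergence and Fatou's lemma, we may restrict $j$ to a finite set.

### 5.2. A martingale lemma

**Lemma 6.** *Let $1<r,s<\infty$, and let $(\mathcal F_k)$ be a $\sigma$-finite filtration. For $1\le k\le m$ and $1\le t\le N$, let $h_{k,t}\in L^s$ be nonnegative and $\mathcal F_k$-measurable. Suppose that $\mathbb E(h_{k,t}|\mathcal F_{k-1})\le v_k$ for all $t$. Then, with $h^*=\max_{k,t}h_{k,t}$,*
$$\Big\|\max_t\sum_kh_{k,t}\Big\|_s\lesssim_{r,s}N^{1/r}\Big(\Big\|\sum_kv_k\Big\|_s+\|h^*\|_s\Big).$$

*Proof.* Let $S_{k,t}=\sum_{k'\le k}h_{k',t}$ and $X_k=(\sum_tS_{k,t}^r)^{1/r}$. With the convention $0/0=0$, put
$$g_k=\sum_th_{k,t}\,(S_{k-1,t}/X_{k-1})^{r-1}.$$
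The coefficients of the $h_{k,t}$ are $\mathcal F_{k-1}$-measurable, and their sum is at most $N^{1/r}$. So $g_k\le N^{1/r}h^*$ and $\mathbb E(g_k|\mathcal F_{k-1})\le N^{1/r}v_k$.

By convexity of the $\ell^r$ norm,
$$X_k-X_{k-1}\le\sum_th_{k,t}\,(S_{k,t}/X_k)^{r-1}.$$
At a given point, sum this over those $k$ for which $X_k>2N^{1/r}h^*$. The terms with $h_{k,t}\le S_{k-1,t}$ contribute at most $2^{r-1}\sum g_k$.

Every other term has $S_{k,t}\le2h^*$. For each $t$, the corresponding $h_{k,t}$ therefore sum to at most $2h^*$, and their coefficients are at most $N^{-1+1/r}$. Hence
$$\max_tS_{m,t}\le X_m\le4N^{1/r}h^*+2^{r-1}\sum_kg_k.$$

It remains to apply the scalar Burkholder–Rosenthal inequality (cf. [5]), whose proof is short. With $Y_k=\sum_{k'\le k}g_{k'}$,
$$Y_m^s\le s\sum_k g_kY_k^{s-1}\lesssim\sum_kg_kY_{k-1}^{s-1}+(\max_kg_k)^{s-1}Y_m.$$
Integrate, condition the $k$th term on $\mathcal F_{k-1}$, and use Hölder's inequality. This gives
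$$\|Y_m\|_s\lesssim\Big\|\sum_k\mathbb E(g_k|\mathcal F_{k-1})\Big\|_s+\|\max_k g_k\|_s,$$
and the lemma follows. ∎

### 5.3. Proof of (5.2)

We use the vector-valued Littlewood–Paley inequality
$$\Big\|\,\Big\|\sum_jF_{\nu,j}\Big\|_{\ell^r_\nu}\Big\|_p\lesssim_r\Big\|\,\Big\|\Big(\sum_j|F_{\nu,j}|^2\Big)^{1/2}\Big\|_{\ell^r_\nu}\Big\|_p,\qquad1<r<\infty.\tag{5.3}$$
It holds when $F_{\nu,j}$ has Fourier support in $|\xi_i|\sim c_\nu2^{-j\alpha_i}$, for arbitrary $c_\nu>0$. It follows from the $A_p$-weighted inequality in $x_i$ by extrapolation, and it also holds with an integral in $\nu$.

*Discretization.* Let $h=2^{-(2d+4)l}$. Choose $h$-nets $U_n'\subset U_n$ with at most $N\sim1/h$ points each. Replacing $U_n$ by $U_n'$ in (5.2) causes an error of at most
$$h^{1/2}\Big\|\Big(\sum_n\int_1^2\Big|\sum_j\partial_tT_{(n,j),t}f_{n,j}\Big|^2dt\Big)^{1/2}\Big\|_p .$$
We have the crude bound $|\partial_tT_{\lambda,t}g|\lesssim2^{(d+1)l}M_{\rm str}g$. By (5.3), Fefferman–Stein and (4.3), the error is $\lesssim2^{-l}\|f\|_p$.

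Let $r\ge\max(2,p)$ be large, and put
$$\mathcal S_n=\max_{t\in U_n'}\Big(\sum_j|T_{(n,j),t}f_{n,j}|^2\Big)^{1/2}.$$
By (5.3) with $\nu=(n,t)$, the discretized left side of (5.2) is
$$\lesssim N^{1/r}\Big\|\Big(\sum_n\mathcal S_n^r\Big)^{1/r}\Big\|_p.\tag{5.4}$$
For $p\le2$, (4.4) bounds this by $N^{1/r}2^{-cl}\mathcal K\|f\|_p$. Taking $r$ large proves (5.2) in this case.

*The case $p>2$.* We claim that, with $c>0$ independent of $r$,
$$\|\mathcal S_n\|_p\lesssim l^{1/2}N^{1/r}2^{-cl}\mathcal K\,\Big\|\Big(\sum_j|f_{n,j}|^2\Big)^{1/2}\Big\|_p.\tag{5.5}$$
Given this, bound the $\ell^r$ sum in (5.4) by the $\ell^p$ sum and use (4.3). For large $r$ we obtain (5.2).

To prove (5.5), rescale so that $n=0$, and drop $n$ from the notation. Let $\mathcal D_j$ be the partition of $\mathbb R^d$ into dyadic rectangles with sides $2^{\lfloor j\alpha_1\rfloor},\dots,2^{\lfloor j\alpha_d\rfloor}$. These partitions are nested. Let $\mathbb E_j$ be the corresponding conditional expectations, and let $L=\lceil l/\alpha_1\rceil$.

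Define $h_{j,t}(x)$ to be the supremum of $|T_{j,t}f_j|^2$ over the cell of $\mathcal D_{j-L}$ that contains $x$. Put $\Omega^{(j)}=(\det\Delta_j)^{-1}\Omega(\Delta_j^{-1}\cdot)$. We claim that
$$\big\|\max_th_{j,t}^{1/2}\big\|_p\lesssim2^{-cl}\mathcal K\|f_j\|_p,\qquad\mathbb E_jh_{j,t}\lesssim2^{-2l/d}\,\Omega^{(j)}*|f_j|^2.\tag{5.6}$$

To check this, rescale by $\Delta_j$. The cells of $\mathcal D_j$ then have sides $\sim1$, and those of $\mathcal D_{j-L}$ have sides at most $2^{-l}$. The function $F=\mu_l(tD)f_j$ has frequencies $O(2^l)$, so
$$h_{j,t}^{1/2}\lesssim\Omega_{2^l}*|F|.$$
With (4.2), this gives the first bound in (5.6). It also gives $\mathbb E_jh_{j,t}\lesssim\Omega*|F|^2$.

By van der Corput's lemma, $|\mu_l|\lesssim2^{-l/d}$. Outside a fixed ball, the kernel of $\mu_l(tD)$ is $O(2^{-l}\Omega)$. So the part of the kernel inside the ball defines an operator of norm $O(2^{-l/d})$ on $L^2$. Since $\Omega$ is essentially constant on unit cubes and $\Omega*\Omega\lesssim\Omega$, it follows that
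$$\Omega*|F|^2\lesssim2^{-2l/d}\,\Omega*|f_j|^2.$$
This proves (5.6).

Split the indices $j$ into residue classes modulo $L$, and list each class in decreasing order. Within a class, the $h_{j,t}$ are adapted to the filtration generated by the partitions $\mathcal D_{j-L}$, and the preceding partition is $\mathcal D_j$. Apply Lemma 6 to each class with $s=p/2$. By (5.6),
$$\|\mathcal S_0\|_p^2\lesssim LN^{1/r}\Big(2^{-2l/d}\Big\|\sum_j\Omega^{(j)}*|f_j|^2\Big\|_{p/2}+(2^{-cl}\mathcal K)^2\Big(\sum_j\|f_j\|_p^p\Big)^{2/p}\Big).$$
By duality and the boundedness of $M_{\rm str}$ on $L^{(p/2)'}$, the first norm is $\lesssim\|\sum|f_j|^2\|_{p/2}$. Since $p>2$, also $(\sum\|f_j\|_p^p)^{2/p}\le\|\sum|f_j|^2\|_{p/2}$. This proves (5.5), and completes the upper bounds in Theorem 1. ∎

## 6. Lower bounds

### 6.1. The term $\mathcal K_p$

Choose $s_0$ such that $\gamma(s_0),\gamma'(s_0),\dots,\gamma^{(d-1)}(s_0)$ are linearly independent. For a monomial curve, $s_0=1$ works.

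In Theorem 2, such a point exists in any interval on which $\chi>0$. Suppose not, and let $e(s)$ be a smooth unit normal to $\gamma',\dots,\gamma^{(d-1)}$. Then $\langle\gamma,e\rangle=0$ throughout the interval. Differentiating gives
$$\langle\gamma^{(j)},e^{(i)}\rangle=0\quad(i+j\le d-1),\qquad\langle\gamma^{(d-i)},e^{(i)}\rangle=\pm\langle\gamma^{(d)},e\rangle\ne0.$$
So $e,e',\dots,e^{(d-1)}$ is a basis orthogonal to $\gamma$. This forces $\gamma\equiv0$ on the interval, a contradiction.

By rescaling, it suffices to consider dilations in one set $E=U_n$. Let $\delta$ be small, and let $N=N(E,\delta)$.

*The ball example.* Let $f\ge0$ be a bump equal to $1$ on $B(0,C\delta)$ and supported in $B(0,2C\delta)$. Suppose that $x$ is within $\delta$ of $-t\gamma(s)$, where $t\in E$ and $|s-s_0|\le c$. Then the integral of $f$ along $x+t\gamma$ is $\gtrsim\delta$. The map $(t,s)\mapsto t\gamma(s)$ is bi-Lipschitz for $1\le t\le 2$ and $|s-s_0|\le c$. So these $x$ fill a set of measure $\gtrsim N\delta^{d-1}$. The operator norm is therefore $\gtrsim\delta^{1-1/p}N^{1/p}$.

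*The Knapp example.* Let
$$P=\Big\{\sum_{j=1}^d y_j\gamma^{(j)}(s_0):|y_j|\le\delta^{j/d}\Big\},$$
and let $f\ge0$ be a bump equal to $1$ on $CP$ and supported in $2CP$. If $x\in P-t\gamma(s_0)$, then $x+t\gamma(s)\in CP$ for $|s-s_0|\le\delta^{1/d}$. The vector $\gamma(s_0)$ has a nonzero $\gamma^{(d)}(s_0)$-component. So these translates of $P$ are disjoint for $C'\delta$-separated values of $t$. The operator norm is therefore $\gtrsim\delta^{1/d}N^{1/p}$.

Both examples apply to $\mathcal H^U$. The two branches are distinct orbits of a dilation group, so the negative branch is at positive distance from $\gamma([s_0-c,s_0+c])$. For small $\delta$ only $s>0$ contributes, and there is no cancellation.

Values of $\delta$ bounded below contribute $O(1)$ to $\mathcal K_p$, and are covered by one fixed small $\delta$. This proves all the lower bounds by $\mathcal K_p(U)$, and completes the proof of Theorem 2.

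### 6.2. The logarithmic term

This bound is due to [13, 22] for the curves considered there. We adapt their argument to our class. Since $\mathcal K_p\ge1$, and since we may pass to subsets of $U$, we may assume that $\mathfrak N=\mathfrak N(U)$ is large and finite.

The multiplier $m(\xi)=\sum_j\mu(\Delta_j\xi)$ of $H_1$ is invariant under $\xi\mapsto(r^{\alpha_i}\xi_i)_i$ for $r>0$. It is bounded and locally Hölder continuous away from $0$, because $|\mu(\xi)|\lesssim\min(|\xi|,|\xi|^{-1/d})$ and $|\nabla\mu|\lesssim1$. The Frullani and Dirichlet integrals give
$$m(\pm e_j)=\frac1{\alpha_j}\Big(\log\Big|\frac{c_j^-}{c_j^+}\Big|\pm\frac{\pi i}2\big(\operatorname{sgn}c_j^+-\operatorname{sgn}c_j^-\big)\Big).$$
If these $2d$ numbers were all equal, we would have $\gamma(-s)=\gamma(\tau s)$ for some $\tau>0$ and all $s>0$. This is excluded. So there are $j<k$ and signs $\epsilon,\epsilon'$ with
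$$m_1:=m(\epsilon e_j)\ne m_2:=m(\epsilon'e_k).$$

On the quadrant $\{\epsilon\xi_j>0,\ \epsilon'\xi_k>0\}$ of the $(\xi_j,\xi_k)$-plane, put $v(\xi)=|\xi_j|^{1/\alpha_j}|\xi_k|^{-1/\alpha_k}$. Then $v(u\xi)=u^\kappa v(\xi)$, where $\kappa=1/\alpha_j-1/\alpha_k>0$. For some $c>0$,
$$m=m_1+O(v^{-c}),\qquad m=m_2+O(v^c).$$

Let $\Lambda=\mathfrak N^{1/c}$. Choose $U'=\{u_1<\dots<u_J\}\subset U$ such that $(u_{a+1}/u_a)^\kappa\ge2\Lambda^2$, the number $J+1$ is a power of $2$, and $\mathfrak N/\log\mathfrak N\lesssim J\le\mathfrak N$. The sets
$$S_a=\{\xi:1/(2\Lambda)<v(u_a\xi)<1/\Lambda\}$$
are disjoint. They are open and invariant under the nonisotropic dilations, so they contain arbitrarily large balls. On $S_a$ we have
$$m(u_b\xi)=m_2+O(1/\mathfrak N)\quad(b\le a),\qquad m(u_b\xi)=m_1+O(1/\mathfrak N)\quad(b>a).$$
For the planar function $f$ given by (Ka), it follows that
$$m(u_bD)f=m_1f+(m_2-m_1)\sum_{a\ge b}f_a+O_{L^2}\big(\|f\|_2/\mathfrak N\big).$$
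The maximum over $b$ of the errors has $L^2$ norm $O(\|f\|_2)$. So the planar maximal operator has $L^2$ norm $\gtrsim\sqrt{\log\mathfrak N}$. Tensor $f$ with increasingly wide bumps in the other variables, and use the continuity of $m$. This gives
$$\|\mathcal H^{U'}\|_{2\to2}\gtrsim\sqrt{\log\mathfrak N}.$$

Finally, $\mathcal K_q(U')\lesssim1$ for every $q>1$. The upper bound already proved gives $\|\mathcal H^{U'}\|_{p'\to p'}\lesssim\sqrt{\log\mathfrak N}$. By interpolation,
$$\|\mathcal H^{U'}\|_{2\to2}^2\lesssim\|\mathcal H^{U'}\|_{p\to p}\,\|\mathcal H^{U'}\|_{p'\to p'}.$$
Hence $\|\mathcal H^U\|_{p\to p}\ge\|\mathcal H^{U'}\|_{p\to p}\gtrsim\sqrt{\log\mathfrak N}$. This completes the proof of Theorem 1. ∎

## References

1. D. Beltran, S. Guo, J. Hickman, A. Seeger, *Sharp $L^p$ bounds for the helical maximal function*, arXiv:2102.08272.
2. D. Beltran, J. Hickman, *A counterexample for local smoothing for averages over curves*, arXiv:2505.07788.
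3. J. Bourgain, *Averages in the plane over convex curves and maximal operators*, J. Analyse Math. 47 (1986).
4. J. Bourgain, C. Demeter, L. Guth, *Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three*, Ann. of Math. 184 (2016).
5. D. L. Burkholder, *Distribution function inequalities for martingales*, Ann. Probab. 1 (1973).
6. A. Carbery, *Differentiation in lacunary directions and an extension of the Marcinkiewicz multiplier theorem*, Ann. Inst. Fourier 38 (1988).
7. S.-Y. A. Chang, J. M. Wilson, T. H. Wolff, *Some weighted norm inequalities concerning the Schrödinger operators*, Comment. Math. Helv. 60 (1985).
8. S. Gan, S. Guo, H. Wang, *A restricted projection problem for fractal sets in $\mathbb R^n$*, Camb. J. Math. 12 (2024).
9. S. Gan, D. Maldague, C. Oh, *Sharp local smoothing estimates for curve averages*, arXiv:2507.09696.
10. S. Gan, C. Oh, J. Shin, *Sharp helical maximal estimates in all dimensions*, arXiv:2610.37250.
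11. L. Grafakos, P. Honzík, A. Seeger, *On maximal functions for Mikhlin–Hörmander multipliers*, Adv. Math. 204 (2006).
12. S. Guo, Z. K. Li, P.-L. Yung, P. Zorin-Kranich, *A short proof of $\ell^2$ decoupling for the moment curve*, Amer. J. Math. 143 (2021).
13. S. Guo, J. Roos, A. Seeger, P.-L. Yung, *A maximal function for families of Hilbert transforms along homogeneous curves*, Math. Ann. 377 (2020).
14. S. Guo, J. Roos, A. Seeger, P.-L. Yung, *Maximal functions associated with families of homogeneous curves: $L^p$ bounds for $p\le2$*, Proc. Edinb. Math. Soc. 63 (2020).
15. L. Guth, A. Iosevich, Y. Ou, H. Wang, *On Falconer's distance set problem in the plane*, Invent. Math. 219 (2020).
16. G. A. Karagulyan, *On unboundedness of maximal operators for directional Hilbert transforms*, Proc. Amer. Math. Soc. 135 (2007).
17. H. Ko, S. Lee, S. Oh, *Maximal estimates for averages over space curves*, Invent. Math. 228 (2022).
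18. H. Ko, S. Lee, S. Oh, *Sharp smoothing properties of averages over curves*, Forum Math. Pi 11 (2023).
19. G. Mockenhaupt, A. Seeger, C. D. Sogge, *Wave front sets, local smoothing and Bourgain's circular maximal theorem*, Ann. of Math. 136 (1992).
20. M. Pramanik, A. Seeger, *$L^p$ regularity of averages over curves and bounds for associated maximal operators*, Amer. J. Math. 129 (2007).
21. A. Seeger, S. Wainger, J. Wright, *Pointwise convergence of spherical means*, Math. Proc. Cambridge Philos. Soc. 118 (1995).
22. R. Wan, *Sharp maximal function estimates for Hilbert transforms along monomial curves in higher dimensions*, arXiv:2305.09110.
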